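\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
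\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{A prime geodesic theorem with error term for arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
{\small The higher rank prime geodesic theorem is proved for all locally symmetric spaces of noncompact type and finite volume. For irreducible lattices an explicit power saving is obtained on every Cartan subgroup. Deitmar's conjecture on the unweighted count is shown to hold only for products of rank one spaces. Class numbers in all degrees and signatures are treated as an application.}

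\tableofcontents

\newpage

\begin{center}{\bf Introduction}\end{center}

Prime geodesic theorems describe how the number of closed geodesics grows with the length. On a suitably scaled space of rank one, the primitive lengths of the closed geodesics of length at most $\log T$ add up to about $T$. In the absence of small eigenvalues the trace formula bounds the error by $T^{3/4+\eps}$ for hyperbolic surfaces \cite{Ra} and by $T^{5/6+\eps}$ for hyperbolic $3$-manifolds \cite{Sa}.

Deitmar \cite{D1} found the counterpart for a compact space $\Ga\bs G/K$ of rank $r$. A regular closed geodesic has $r$ length coordinates $l_1,\dots,l_r$ and lies in a compact flat. Let $\Psi(T)$ be the sum of the volumes of these flats over all homotopy classes with $e^{l_k}\le T_k$. He proved that, as all $T_k$ tend to infinity,
$$
\Psi(T)\ \sim\ V:=T_1\cdots T_r .
$$
Singular geodesics were treated in \cite{D2} for cocompact lattices under a regularity hypothesis, the group $\SL_3(\Z)$ in \cite{DH,DGS}, and equidistribution in cones in \cite{GGW}. The strongest results known to us are those of Dang and Li. They count regular geodesics with an unspecified power saving, in dilates of a ball or a fixed box if $\Ga$ is irreducible and cocompact \cite{DL2}, and in balls if $\Ga$ has finite index in $\SL_d(\Z)$ \cite{DL1}. An extension to other non-uniform lattices is announced in \cite{DL2}.

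Our main result is as follows. Let $\Ga$ be any irreducible lattice; only compact flats are counted. Let $p\ge2$ be such that the matrix coefficients of $L^2_0(\Ga\bs G)$ are in $L^{p+\eps}$. Let $n$ be the largest number of positive roots, counted with multiplicity, which are not orthogonal to a given simple root. There is an elementary function $\Psi_0(T)\sim V$ such that
$$
\Psi(T)\ =\ \Psi_0(T)+O\bigl(V^{1-\frac1{p(n+1)}+\eps}\bigr)
$$
whenever all $T_k\ge V^{1/(p(n+1))}$. With $\dim G$ in place of $n+1$ this holds for all $T_k\ge1$. For $p=2$ one recovers the exponents $3/4$ and $5/6$ above, and for $\SL_d(\Z)$ the saving is $1/(4(d-1)^2)$. With smooth weights away from the walls the error is $O(V^{1-1/p+\eps})$. The saving $1/(p\dim G)$ is also obtained for arbitrary convex regions, with prescribed holonomy, and on every Cartan subgroup. This covers singular geodesics with regular holonomy.

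In \cite{D1} it is conjectured that the number of homotopy classes, counted without weights, is asymptotic to $\prod_kT_k/\log T_k$. We show that this is true exactly when $\Ga$ is a direct product of rank one lattices. In all other cases the number is asymptotically at most $3/4$ of the predicted one, no matter how the $T_k$ tend to infinity.

The proofs rest on an estimate for the trace of a convolution operator truncated high up in the cusps. Its eigenvalues are bounded by applying the spectral gap to a large power of the operator. Their number is controlled by the derivatives of the test function. A sharp cutoff in $l_k$ forces large derivatives only along the roots not orthogonal to the $k$th simple root, and this is the source of the number $n$.

Several ideas are borrowed. The test functions are modelled on those of \cite{D1}. Moving along a flat to compare the mass at different heights is an idea of \cite{DL1}. The smoothing in Lemma \ref{crude} is that of lattice point counting \cite{GN}. The square root scaling in Proposition \ref{fine} is familiar from semiclassical analysis \cite{FT,NV}.

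We do not reach square root cancellation for sharp cutoffs, which is open even for $\SL_2(\Z)$, although arithmetic methods improve on $3/4$ there \cite{SY}. Nor do we find the true order of the unweighted count.

The appendix translates the results into asymptotics for class numbers.

\section{Periodic orbits}

In this section we define the counting measure and locate the periodic orbits relative to the cusps.

Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. For torsion-free lattices, as in \cite{D1}, these two conditions are no restriction. Fix a maximal compact subgroup $K$ with Cartan involution $\theta$, the associated norm $|\cdot|$ on the real Lie algebra $\fg$, and a minimal parabolic $MAN$ with $\theta$-stable $MA$. Let $W$ be the Weyl group of $A$, let $A^+$ be the open positive chamber and $r=\dim A$. Write $2\rho=\al_1+\dots+\al_r$, where the $\al_k$ are positive multiples of the simple roots, and put $l_k(a)=\al_k(\log a)$. As in \cite{D1} we take $da=dl_1\cdots dl_r$ and $\vol(M)=1$.

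Let $\|g\|$ be the operator norm of $\Ad(g)$ on the exterior algebra of $\fg$. It is submultiplicative and $K$-bi-invariant, $\|g^{-1}\|=\|g\|$, and $\|a\|=a^{2\rho}$ on $A^+$. With Harish-Chandra's function $\Xi$ one has
\begin{equation}\label{basic}
\vol\{g:\|g\|\le V\}\ll V^{1+\eps},\qquad \Xi(g)\ll\|g\|^{-1/2+\eps}.
\end{equation}
We write $B_\eta$ for the ball of radius $\eta$ about $1$ in the left invariant metric. The letters $c,C$ denote positive constants. All constants may depend on the lattice and on $\eps$.

Unless stated otherwise, $\Ga$ is an irreducible lattice in $G$ and $X=\Ga\bs G$. Let $\sigma$ be the representation on $L^2(X)$ and $\sigma_0$ its part orthogonal to the constants. Fix $p\ge2$ such that, for a dense set of vectors $u$, the function $\langle\sigma_0(g)u,u\rangle$ lies in $L^q(G)$ for all $q>p$. Such a $p$ always exists, see \cite[Section 1]{KS}. For every lattice in $\PSL_d(\R)$, $d\ge3$, one can take $p=2(d-1)$ by \cite{Oh}, and for the modular group $p=2$.

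The normalizer $\tilde\Ga$ of $\Ga$ is again a lattice. We fix a coset $\La=\ga_0\Ga\subset\tilde\Ga$. The main case is $\La=\Ga$; the others are needed for reducible lattices and in Section \ref{unweighted}. Two situations will be treated together:
\begin{itemize}
\item[(I)] $L=AM$ and $L'=A^+M$;
\item[(II)] $L$ is a $\theta$-stable Cartan subgroup with a Haar measure, and $L'$ is the set of its regular elements.
\end{itemize}
In both, $L=A_L\times M_L$ with a central vector group $A_L$ and $M_L=L\cap K$. Let $\fq=\fl^\perp$ and
$$
D(l)=|\det(1-\Ad(l)\mid\fq)|\ \ll\ \|l\|.
$$
This function has no zeros on $L'$. An element of $G$ which conjugates one point of $L'$ to another normalizes $\fl$, and in case (I) it lies in $L$. The group $L$ has finite index in the normalizer of $\fl$.

Let $\Ga$ act on pairs by $\delta(\ga,y)=(\delta\ga\delta^{-1},\delta y)$ and set
$$
\CP=\Ga\bs\{(\ga,y)\in\La\times G:\ y^{-1}\ga y\in L'\}.
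$$
The group $L$ acts on $y$ from the right. There are countably many orbits, and each inherits a measure from $L$. The orbit of $(\ga,y)$ is compact if and only if the quotient of centralizers $\Ga_\ga\bs G_\ga$ is. Let $\mu$ be the image on $L'$ of the measure on the compact orbits under $(\ga,y)\mapsto y^{-1}\ga y$.

To make this explicit let $\La=\Ga$. In case (I) the compact orbits correspond to the set $\CE(\Ga)$ of conjugacy classes $[\ga]$ such that $\Ga_\ga\bs G_\ga$ is compact and $\ga$ is $G$-conjugate to some $a_\ga m_\ga\in A^+M$. The volume of the orbit is the volume $\la_\ga$ of the flat, as in \cite{D1}. So for class functions $F$,
$$
\mu(F)=\sum_{[\ga]\in\CE(\Ga)}\la_\ga F(a_\ga m_\ga).
$$
In case (II) each class with compact quotient puts the mass $\vol(\Ga_\ga\bs G_\ga)$ on each of its $G$-conjugates in $L'$.

Define the height $\hgt(x)=\log\min_{\ga\in\tilde\Ga}\|\ga x\|$. It satisfies $|\hgt(xg)-\hgt(x)|\le\log\|g\|$. Let $X_R$ be the compact set of points of height $\le R$.

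\begin{lemma}\label{cusp}
Let $R\ge1$. In (c) and (d) let $(\ga,y)\in\CP$ and $l=y^{-1}\ga y$, with $\|l\|\le e^R$.
\begin{enumerate}
\item $\vol(X\setminus X_R)\ll e^{-cR}$.
\item For fixed compact $\mathcal B\subset G$ one has $\int_{X_R}\#(x^{-1}\Ga x\cap\mathcal B)\,dx\ll R^r$.
\item If the orbit of $(\ga,y)$ is compact, then $\hgt(y)\le CR$.
\item If the orbit is not compact, $\|l\|>1$ and $\hgt(y)\le R$, then there is a unit vector $H\in\fa_L$ with $\hgt(ye^{sH})\ge cs-CR$ for all $s\ge0$.
\end{enumerate}
\end{lemma}

By (c), the measure $\mu$ is finite on bounded sets.

\medskip
\prf
We may assume that $X$ is not compact. For (b) it suffices to cover $X_R$ by the images of $O(R^r)$ sets $g\CC$, with $\CC$ fixed and compact. Indeed, on such an image the integrand is at most the number of preimages of $x$ in $g\CC\mathcal B$, so its integral is at most $\vol(\CC\mathcal B)$.

If $r=1$, then $X$ consists of a compact part and finitely many cusps \cite{GR}, which gives (a) and (b). If $\hgt(y)>CR$, then $\ga$ preserves the horospheres of a cusp. Being semisimple, it fixes a geodesic into that cusp pointwise, so its orbit is not compact. This is (c). Part (d) is void, as $\|l\|>1$ makes $\ga^\Z$ cocompact in $G_\ga$.

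Let $r\ge2$. By arithmeticity \cite{Ma}, $G=\mathbf G(\R)^0$ for an adjoint $\Q$-group $\mathbf G$, and $\tilde\Ga\subset\mathbf G(\Q)$ is arithmetic. Choose a $\tilde\Ga$-stable lattice $\fg_\Z\subset\fg_\Q$ which is closed under brackets. For $0\ne v\in\fg_\Z$ the vectors $\Ad(\tilde\Ga)v$ stay away from zero, whence
\begin{equation}\label{short}
e^{\hgt(y)}\gg|\Ad(y)^{-1}v|^{-1}.
\end{equation}
We use two facts from \cite{Bo}. First, modulo $\Ga$ every $y$ has the form $\xi ab$, where $\xi$ lies in a fixed finite subset of $\mathbf G(\Q)$, $a$ in the closed positive chamber of a maximal $\Q$-split torus, and $b$ in a fixed compact set. The part of $X$ with $|\log a|>R$ has volume $\ll e^{-cR}$. Second, for semisimple $\ga$ the quotient $\Ga_\ga\bs G_\ga$ is compact if and only if $\ga$ centralizes no nontrivial $\Q$-split torus.

Applying (\ref{short}) to the $\xi$-conjugates of rational root vectors gives $1+\hgt(\xi ab)\asymp1+|\log a|$. This proves (a) and (b).

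For (c) let $y=\xi ab$ and $\ga'=\xi^{-1}\ga\xi$. Then $\ga'$ has bounded denominators and $\|a^{-1}\ga'a\|\ll e^R$. Let $\beta$ be a simple $\Q$-root, and let $v$ be a rational vector spanning the top exterior power of the nilradical of the corresponding maximal parabolic. If $v$ has weight $\omega$, then $|a^{-1}\ga'v|\ll e^Ra^{-\omega}$. In the representation generated by $v$, all weights off the line $\R v$ are $\le\omega-\beta$. So $\ga'v\notin\R v$ implies $|a^{-1}\ga'v|\gg a^{\beta-\omega}$, and therefore $a^\beta\ll e^R$. If instead $\ga'v\in\R v$, the semisimple element $\ga$ lies in a proper $\Q$-parabolic, hence in a Levi $\Q$-subgroup, and it centralizes a $\Q$-split torus. For a compact orbit we thus have $a^\beta\ll e^R$ for all $\beta$, which proves (c).

For (d) we may assume $\|y\|\le e^R$, so that $\|\ga\|\le e^{3R}$. Call an integral vector or polynomial \emph{small} if its coefficients are bounded by $e^{O(R)}$. Let $H_0$ generate the Lie algebra of a one dimensional $\Q$-split torus centralized by $\ga$. It lies in $\fg_\ga\subset\Ad(y)\fl$ and has real eigenvalues. Hence it is a positive multiple of $\Ad(y)H$ for a unit vector $H\in\fa_L$, and it lies in the center $\fz$ of $\fg_\ga$. Let $\fu$ be the top eigenspace of $\ad H_0$ and $\fu'$ the sum of the others. Both are rational.

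By Cramer's rule $\fg_\ga$, and then $\fz$, have bases of small vectors. So some small $Z\in\fz$ separates the weights of $\fz$ on $\fg_{\mathbb C}$. The characteristic polynomial $q$ of $\ad Z$ on $\fu'$ is small, and $q(\ad Z)$ has image $\fu$. Applying it to a basis of $\fg_\Z$ we find a small $v\ne0$ in $\fu$. Then $|\Ad(ye^{sH})^{-1}v|\le e^{O(R)-cs}$, and (d) follows from (\ref{short}).
\qed

\section{The trace estimate}

For a bounded measurable function $f$ of compact support on $G$ let
$$
I_R(f)=\int_{X_R}\sum_{\ga\in\La}f(x^{-1}\ga x)\,dx .
$$
Elements $Y\in\fg$ act by $Yf(g)=\frac d{ds}f(e^{sY}g)|_{s=0}$. Fix a basis $(Y_i^0)$ of $\fg$. A \emph{scaled basis of volume $\eta$} is a basis $Y_i=\eta_iY_i^0$ with $0<\eta_i\le1$ and $\prod\eta_i=\eta$.

\begin{theorem}\label{trace} (Trace estimate)\\
There is a ball $B$ about $1$ in $G$, and for each $\eps>0$ there are $m_0,C_0$, such that the following holds. Let $a\in A_L$, $V=\|a\|\ge2$ and $f\in C_c^\infty(BaM_LB)$. Suppose that
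$$
|Y_{i_1}\cdots Y_{i_j}f|\le1\qquad(0\le j\le m_0)
$$
for a scaled basis of volume $\eta$, and let $S\ge\max(1,\vol(\supp f))$. Then for $R\ge C_0\log V$,
$$
I_R(f)=\int_Gf+O\bigl(R^r\eta^{-1}S\,V^{-1/p+\eps}\bigr).
$$
\end{theorem}

The proof takes up the remainder of this section. Let $\chi$ be multiplication by the indicator function of $X_R$, let $\Pi$ be the projection onto the constants, and let $\tau u(x)=u(\ga_0^{-1}x)$. The unitary operator $\tau$ commutes with $\sigma$ and $\chi$, and $\tau\Pi=\Pi$. We view $\sigma_0(f)$ as the operator $\sigma(f)-(\int f)\Pi$ on $L^2(X)$ and put
$$
\CK=\tau\chi\,\sigma_0(f)\,\chi .
$$
As $\tau\sigma(f)$ has the smooth kernel $\sum_{\ga\in\La}f(x^{-1}\ga y)$, the operator $\CK$ is of trace class and
\begin{equation}\label{trK}
\tr\CK=I_R(f)-\frac{\vol(X_R)}{\vol(X)}\int_Gf .
\end{equation}

\begin{lemma}\label{singular}
Let $m\ge2$, $q=2/m$ and $m_0\ge m\dim G$. The singular values of $\CK$ satisfy $\sum_is_i(\CK)^q\ll_mR^r\eta^{-1}S^q$.
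\end{lemma}

\prf
After multiplying the $Y_i^0$ by a constant, we may assume that $(s_i)\mapsto\prod_i\exp(s_iY_i^0)$ is a chart near the unit cube. Integration by parts gives
$$
f(g)=\int_0^1f(e^{-sY}g)\,ds+\int_0^1(1-s)\,(Yf)(e^{-sY}g)\,ds .
$$
Use this for $Y_1,Y_2,\dots$ in turn. It expresses $f$ as a sum of $2^{\dim G}$ convolutions $\kappa*f'$. Here $f'$ is a derivative of $f$ along the $Y_i$, and $\kappa$ is supported in a fixed compact set, with $\|\kappa\|_1\le1$ and $\|\kappa\|_\infty\ll\eta^{-1}$. After $m$ repetitions $f$ is a sum of $O(1)$ terms $\kappa_1*\dots*\kappa_m*f'$ with $\|f'\|_1\le S$. If $\chi'$ is the cutoff to $X_{R+Cm}$, then
$$
\chi\,\sigma(\kappa_1)\cdots\sigma(\kappa_m)=\chi\,(\chi'\sigma(\kappa_1))\cdots(\chi'\sigma(\kappa_m)).
$$
The kernel $\sum_{\ga\in\Ga}\kappa(x^{-1}\ga y)$ has at most $\#(x^{-1}\Ga x\cap\mathcal B)$ nonzero terms, for a fixed compact $\mathcal B$. By the Cauchy--Schwarz inequality and Lemma \ref{cusp}(b),
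$$
\|\chi'\sigma(\kappa)\|_{HS}^2\ll R^r\|\kappa\|_2^2\ll R^r\eta^{-1}.
$$
For Hilbert--Schmidt operators one has $\sum_is_i(A_1\cdots A_m)^q\le\prod_j\|A_j\|_{HS}^q$, and $\sum_is_i^q$ is subadditive for $q\le1$, see \cite{Mc}. The term with $\Pi$ contributes at most $S^q$. The claim follows.
\qed

\begin{lemma}\label{eigen}
If $C_0$ is large in terms of $\eps$, every eigenvalue of $\CK$ is $O(SV^{-1/p+2\eps})$.
\end{lemma}

\prf
Fix an integer $k\ge3+5/\eps$. We will bound $\|\CK^k\|$.

Choose $s\in[0,\dim G]$ such that $\ad(\log a)$ has no eigenvalue in $(s,s+1)$, and let $\fu$ be the sum of the eigenspaces above $s$. Let $v$ be a unit vector in the top exterior power of $\fu$. Then $a$ acts on $v$ by a scalar $V_1\asymp V$, and on the orthogonal complement of $v$ in $\bigwedge^{\dim\fu}\fg$ with norm at most $V_1/e$. The group $M_L$ acts isometrically on both summands. If $B$ is small enough, independently of $a$, each element of $BaM_LB$ therefore preserves the cone $\{u:|u|\le\sqrt2\,|\langle u,v\rangle|\}$ and on it multiplies $|\langle u,v\rangle|$ by at least $V_1/2$. Consequently
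\begin{equation}\label{product}
\|g_1\cdots g_j\|\ge(cV)^j\qquad\text{for }g_1,\dots,g_j\in\supp f .
\end{equation}

Let $\sigma_G$ be the regular representation on $L^2(G)$. Its matrix coefficients at $K$-fixed unit vectors are bounded by $\Xi$, see \cite{CHH}. We have $|f|\le\varphi$, where $\varphi$ is the $K$-bi-invariant indicator function of $\{\|g\|\le CV\}$, and $\|\varphi\|_1\ll V^2$. Hence $\|\sigma_G(\varphi)\sigma_G(g)\sigma_G(\varphi)\|\ll V^4\,\Xi(g)$. Let $\phi$ be either of the convolution powers $f^{*k}$ and $|f|^{*k}$. Since $|\phi|\le\varphi*|f|^{*(k-2)}*\varphi$, we get from (\ref{basic}) and (\ref{product}) that
$$
\|\sigma_G(\phi)\|\ll S^kV^{5-k(1/2-\eps)}.
$$

To pass to $\sigma_0$ we follow \cite{CHH}. Put $\psi=\phi^**\phi$ and let $q>p$. For a dense set of $u$, H\"older's inequality gives
$$
\langle\sigma_0(\psi)^ju,u\rangle\le C_u\|\psi^{*j}\|_1^{1-2/q}\|\psi^{*j}\|_2^{2/q},
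$$
and $\|\psi^{*j}\|_2\le\|\sigma_G(\psi)\|^{j-1}\|\psi\|_2$. Take $j$th roots, let $j\to\infty$ and then $q\to p$. The spectral theorem yields
\begin{equation}\label{power}
\|\sigma_0(\phi)\|\le\|\phi\|_1^{1-2/p}\|\sigma_G(\phi)\|^{2/p}\ll\bigl(SV^{-1/p+2\eps}\bigr)^k .
\end{equation}

It remains to insert the cutoffs. Let $Z$ be the set of points of height $>R-k\log(CV)$. For large $C_0$, Lemma \ref{cusp}(a) gives $\vol(Z)\ll V^{-2k}$. In particular $\chi\Pi$ and $\Pi\chi$ differ from $\Pi$ by $O(V^{-k})$ in norm. With $\CK_1=\chi\sigma(f)\chi$ it follows that
$$
\tau^{-k}\CK^k=\CK_1^k-\Bigl(\int f\Bigr)^k\Pi+O(S^kV^{-k})
=\sigma_0(f^{*k})+\bigl(\CK_1^k-\sigma(f)^k\bigr)+O(S^kV^{-k}).
$$
The difference in brackets is an integral over those paths $x,xg_1,\dots,xg_1\cdots g_k$, with $g_i\in\supp f$, which do not stay in $X_R$. Such a path lies entirely in $Z$. So the difference is dominated pointwise by $1_Z\,\sigma(|f|^{*k})\,1_Z$, whose norm is at most $\|\sigma_0(|f|^{*k})\|+O(S^kV^{-2k})$. Now (\ref{power}) gives $\|\CK^k\|\ll(SV^{-1/p+2\eps})^k$.
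\qed

Let $z_i$ be the eigenvalues of $\CK$. Lidskii's theorem $\tr\CK=\sum z_i$ and Weyl's inequality $\sum|z_i|^q\le\sum s_i^q$, for which see \cite{Si}, give
$$
|\tr\CK|\le\max_i|z_i|^{1-q}\sum_is_i(\CK)^q\ll R^r\eta^{-1}S\,V^{-1/p+2\eps+q}.
$$
Take $q\le\eps$. Theorem \ref{trace} follows from (\ref{trK}) and Lemma \ref{cusp}(a).
\qed

\section{The prime geodesic theorem}

For $k=1,\dots,r$ let
$$
n_k=\sum_{\al>0,\ \langle\al,\al_k\rangle\ne0}\dim\fg_\al,\qquad n=\max_kn_k ,
$$
where $\al$ runs over the roots of $A$. For $\PSL_d(\R)$ one has $n=2d-3$. In case (I) and for $T_1,\dots,T_r\ge1$ let $E_T=\{am:0<l_k(a)\le\log T_k\text{ for all }k\}$ and
$$
\Psi(T)=\mu(E_T),\qquad
\Psi_0(T)=\int_{E_T}D=\int_{E_T}a^{2\rho}\det(1-(am)^{-1}\mid\mathfrak n)^2\,da\,dm .
$$
For $\La=\Ga$ the function $\Psi(T)$ is the sum of $\la_\ga$ over all $[\ga]\in\CE(\Ga)$ with $a_\ga^{\al_k}\le T_k$. Expanding the determinant shows that $\Psi_0$ is elementary and that $\Psi_0(T)=T_1\cdots T_r\,(1+O((\min T_k)^{-c}))$.

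\begin{theorem}\label{main} (Prime Geodesic Theorem)\\
Let $\Ga$ be an irreducible lattice. For all $T_1,\dots,T_r\ge1$ and $V=T_1\cdots T_r$,
$$
\Psi(T)=\Psi_0(T)+O\Bigl(V^{1-\frac1{p(n+1)}+\eps}+\Bigl(\frac V{\min_kT_k}\Bigr)^{1-\frac1{p\dim G}+\eps}\Bigr).
$$
\end{theorem}

\begin{theorem}\label{general}
In case (I) or (II), fix $E_0\subset M_L$ whose boundary lies in finitely many compact smooth hypersurfaces. Let $\CC\subset\fa_L$ be convex, with $\|\cdot\|\le V$ on $\exp\CC$, and let $E=\exp(\CC)E_0\cap L'$. Then, uniformly in $\CC$,
$$
\mu(E)=\int_ED(l)\,dl+O\bigl(V^{1-\frac1{p\dim G}+\eps}\bigr).
$$
\end{theorem}

We prove the two theorems together. Let $\Omega=\{Z\in\fq:|Z|<c_0\}$ and $\Phi(Z,l)=e^Zle^{-Z}$. For small $c_0$ the map $\Phi$ is injective on $\Omega\times L'$. Indeed, $\Phi(Z,l)=\Phi(Z',l')$ implies that $e^{-Z'}e^Z$ normalizes $\fl$, so it lies in $L$, and $Z=Z'$.

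Put $J(Z)=(1-e^{-\ad Z})/\ad Z$. The curve $(Z+s\dot Z,e^{s\dot l}l)$ is mapped by $\Phi$ to a curve tangent to the right invariant field
\begin{equation}\label{diff}
Y=e^{\ad Z}\bigl((1-\Ad l)J(Z)\dot Z+\dot l\,\bigr).
\end{equation}
So $\Phi$ is an open embedding of $\Omega\times L'$. It pulls the Haar measure back to $D(l)\,d\nu(Z)\,dl$, where $\nu$ is the quotient measure of $G/L$ in the chart $\Omega$.

A \emph{cell of size $V$} is a set $Q=a\exp(U_0)M_L$, where $a\in A_L$, $\|a\|=V$, and $U_0$ is a fixed closed ball about zero in $\fa_L$. We take $c_0$ and $U_0$ so small that $B_{4c_0}\Phi(\overline\Omega\times Q)\subset BaM_LB$ and $\log\|e^Z\|\le1$ on $\Omega$. The set $\{\|l\|\le V\}$ is covered by $O(V^\eps)$ cells, and the cells of bounded size contribute $O(1)$ to both sides. So we fix a cell $Q$ of large size $V$ and put $R=C_0\log V$, with $C_0$ large in terms of $\eps$. For $\eta\le c_0$ let $\kappa_\eta\in C_c^\infty(B_\eta)$ be nonnegative, of integral one, and with derivatives of order $j$ of $L^1$-norm $O(\eta^{-j})$.

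\begin{lemma}\label{unfold}
Let $w\ge0$ be bounded and measurable on $\Omega$. Let $F$ be measurable on $L'$, zero outside $Q$, with $|F|\le1$. Define $f(\Phi(Z,l))=w(Z)F(l)$, and $f=0$ elsewhere. Then
$$
\int_Gf=\nu(w)\int_LFD,\qquad I_R(f)=\nu(w)\bigl(\mu(F)+O(V^{1-1/p+\eps})\bigr).
$$
\end{lemma}

\prf
The first formula is the change of variables above. For the second, the substitution $x=ye^{-Z}$ gives
$$
I_R(f)=\int_\Omega w(Z)\int_\CP1_{X_R}(ye^{-Z})\,F(y^{-1}\ga y)\,dy\,d\nu(Z).
$$
By Lemma \ref{cusp}(c) the compact orbits contribute exactly $\nu(w)\mu(F)$. Let $\CP^*$ be the set of points on non-compact orbits with $y^{-1}\ga y\in Q$. We have to bound the volume of $\CP^*\cap\{\hgt\le R+1\}$.

By Lemma \ref{cusp}(d) and continuity, each point of this set is moved to height exactly $R+3$ by some $b\in A_L$ with $|\log b|\ll R$. All elements in a ball of fixed radius about $b$ move it to a height in $[R+2,R+4]$. Since $A_L$ preserves $\CP^*$ and its measure, Fubini's theorem gives
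$$
\vol(\CP^*\cap\{\hgt\le R+1\})\ll R^r\vol(\CP^*\cap\{R+2\le\hgt\le R+4\}).
$$
The function $f_1=\kappa_{c_0}*1_{B_{c_0}\Phi(\Omega\times Q)}$ is nonnegative and equals one on $\Phi(\Omega\times Q)$. By the same substitution, the volume on the right is $\ll I_{R+5}(f_1)-I_R(f_1)$. Apply Theorem \ref{trace} to both terms, with $\eta=1$ and $S\ll V^{1+\eps}$. The main terms cancel, and the lemma follows.
\qed

\begin{lemma}\label{crude}
Let $E\subset Q\cap L'$. Assume that for each $\eta<1$ the boundary of $E$ in $L$ is covered by $O(\eta^{1-\dim L})$ balls of radius $\eta$. Then $\mu(E)=\int_ED+O(V^{1-1/(p\dim G)+\eps})$.
\end{lemma}

\prf
We first note that for small $\eta$ and all $g\in G$,
\begin{equation}\label{double}
\vol(B_\eta gB_\eta)\ll\eta^{\dim G}\|g\| .
\end{equation}
To see this, assume $g=a\in\overline{A^+}$ and write the elements of $B_\eta$ in the coordinates $\bar N\cdot MA\cdot N$. The maps $n\mapsto a^{-1}na$ and $\bar n\mapsto a\bar na^{-1}$ do not expand. Hence each element of $B_\eta aB_\eta$ has the form $\bar n\,a\,l\,n$, with $\bar n\in\bar N$, $l\in MA$ and $n\in N$ within $O(\eta)$ of $1$. The Haar density in these coordinates is $\asymp a^{2\rho}$, which proves (\ref{double}).

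Let $\Sigma=\Phi(\Omega\times E)$. As $\Phi$ is open on $\Omega\times L'$, we have $\partial\Sigma\subset\Phi(\partial(\Omega\times E))$. Cover $\partial(\Omega\times E)$ by $O(\eta^{1-\dim G})$ balls of radius $\eta$. Then (\ref{double}) shows that $\vol(B_{3\eta}\,\partial\Sigma)\ll\eta V$. Define
$$
f_\eta^+=\kappa_\eta*1_{B_\eta\Sigma},\qquad f_\eta^-=\kappa_\eta*1_{\{g:\,B_\eta g\subset\Sigma\}} .
$$
Then $f_\eta^-\le1_\Sigma\le f_\eta^+$, with equality outside $B_{2\eta}\,\partial\Sigma$. The difference $f^\pm_{\eta/2}-f^\pm_\eta$ has support of volume $\ll\eta V$ and bounded derivatives along the basis $(\eta Y_i^0)$. Apply Theorem \ref{trace} to $f^\pm_{c_0}$ and to these differences, and add. For $\eta=2^{-j}c_0\ge V^{-1}$ we obtain
$$
I_R(f_\eta^\pm)=\vol(\Sigma)+O\bigl(\eta V+\eta^{1-\dim G}V^{1-1/p+\eps}\bigr).
$$
The same then holds for $I_R(1_\Sigma)$. Choose $\eta\asymp V^{-1/(p\dim G)}$ and use Lemma \ref{unfold} with $w=1$.
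\qed

Theorem \ref{general} follows by cutting $\CC$ along a grid of small cubes. The covering hypothesis holds uniformly for the boundaries of convex subsets of a cube. In case (II) it also holds for $L\setminus L'$, which is a finite union of closed subgroups of smaller dimension.

For Theorem \ref{main} we adapt $w$ to the function $F$. The case $e_1=\dots=e_r=1$ of the next proposition is the smoothed theorem mentioned in the introduction.

\begin{proposition}\label{fine}
In case (I) let $0<e_k\le1$ and $\prod_ke_k^{n_k+1}\ge V^{-1}$. Let $F(am)=\prod_kF_k(l_k(a))$ vanish outside $Q$. Suppose that $F_k$ is smooth, that its support lies in $[\frac12,\infty)$ and has measure $O(e_k)$, and that $F_k^{(j)}\ll_je_k^{-j}$ for all $j\ge0$. Then
$$
\mu(F)=\int_LFD+O\Bigl(V^{1-1/p+\eps}\prod_ke_k^{-n_k}\Bigr).
$$
\end{proposition}

\prf
For a root $\al$ put
$$
\eta_\al=\prod_{k:\,\langle\al,\al_k\rangle\ne0}e_k^{1/2}.
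$$
Let $H_1,\dots,H_r$ be the basis of $\fa$ dual to the $\al_k$. We use the scaled basis $(Y_i)$ made up of the $e_kH_k$, an orthonormal basis of $\fm$, and $\eta_\al$ times an orthonormal basis of each $\fg_\al$. Its volume is $\eta=\prod_ke_k^{n_k+1}$. Let $|\cdot|_e$ be the norm for which it is orthonormal. Uniformly in the $e_k$,
\begin{equation}\label{bracket}
|[Y,Y']|_e\ll|Y|_e\,|Y'|_e .
\end{equation}
This is clear if one of the two vectors is in $\fl$. If $\al$, $\beta$ and $\al+\beta$ are roots, then $\eta_\al\eta_\beta\le\eta_{\al+\beta}$. Finally, the $\fa$-component of $[\fg_\al,\fg_{-\al}]$ is proportional to the coroot of $\al$. It involves $H_k$ only if $\langle\al,\al_k\rangle\ne0$, and then $\eta_\al^2\le e_k$. This proves (\ref{bracket}).

Let $w(Z)=w_0(|Z|_e)$, where $w_0\ge0$ is smooth, equal to one near zero, and supported in a small fixed interval. Form $f$ as in Lemma \ref{unfold}. Then
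$$
\nu(w)\asymp\prod_ke_k^{n_k},\qquad\vol(\supp f)\ll\eta V .
$$
We claim that all derivatives of $f$ along the $Y_i$ are bounded, uniformly in $Q$ and the $e_k$. Write $Z=\sum z_iY_i$. On $\Omega\times L$, call the fields $\partial/\partial z_i$ and the right invariant fields $Y_i\in\fl$ \emph{basic}. All basic derivatives of $w(Z)F(l)$ are bounded. By (\ref{diff}), the field $Y$ on $G$ corresponds to
\begin{align*}
\dot Z&=\bigl(\pr_\fq J(Z)|_\fq\bigr)^{-1}\bigl((1-\Ad l)|_\fq\bigr)^{-1}\pr_\fq e^{-\ad Z}Y,\\
\dot l&=\pr_\fl e^{-\ad Z}Y-(1-\Ad l)\pr_\fl J(Z)\dot Z .
\end{align*}
So it suffices to see that, on the support of $wF$, the matrix of each factor in the basis $(Y_i)$ is bounded together with all its basic derivatives.

For the factors depending on $Z$ this follows from (\ref{bracket}), because $|Z|_e$ is small. On $\fl$, the operator $\Ad(am)=\Ad(m)$ is trivial on $\fa$ and preserves $\fm$. On $\fg_\al$ it is $a^\al$ times an isometry, and $|\log a^\al|\gg1$ since all $l_k\ge\frac12$. Hence $\Theta=(1-\Ad l)^{-1}$ is bounded on $\fq$. Its derivative along $Y'\in\fl$ is $\Theta\,\ad(Y')\,(\Theta-1)$, so its basic derivatives are bounded as well. The claim is proved.

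Theorem \ref{trace} with $S\asymp\eta V$ now gives $I_R(f)=\int f+O(V^{1-1/p+\eps})$. Divide by $\nu(w)$ and apply Lemma \ref{unfold}.
\qed

We can now prove Theorem \ref{main}. The part of $E_T$ on which some $l_k\le1$ is a disjoint union of at most $r$ boxes, on which $\|l\|\ll T_1\cdots T_r/\min T_k$. By Theorem \ref{general} it produces the second error term. Cut the rest into $O((T_1\cdots T_r)^\eps)$ boxes $\prod_k(s_k,t_k]$ in the coordinates $l_k$, each of which lies in a cell together with a neighbourhood of fixed width. It suffices to treat one such box, in a cell of large size $V$.

Let $u_{k,j}$ be the convolution of $1_{(s_k,t_k]}$ with a standard mollifier supported in $(0,c2^{-j})$. At each point it agrees with $1_{(s_k,t_k]}$ for large $j$. Put $\phi_{k,0}=u_{k,0}$ and $\phi_{k,j}=u_{k,j}-u_{k,j-1}$. For $j\ge1$ this function is supported within $c2^{1-j}$ of the endpoints. So $\phi_{k,j}$ satisfies the hypotheses on $F_k$ in Proposition \ref{fine} with $e_k=2^{-j}$. Choose $v_{k,j}\ge0$ which satisfies the same hypotheses and equals one on the supports of all $\phi_{k,i}$ with $i\ge j$.

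For $\mathbf j=(j_1,\dots,j_r)$ write $|\mathbf j|=\sum j_k$, $\phi_{\mathbf j}=\prod_k\phi_{k,j_k}(l_k)$, and similarly $v_{\mathbf j}$. The indicator function of the box is $\sum_{\mathbf j}\phi_{\mathbf j}$. For $m\ge1$ we have
$$
\Bigl|1_{\rm box}-\sum_{|\mathbf j|\le m}\phi_{\mathbf j}\Bigr|\ \ll\ m^r\sum_{|\mathbf j|=m}v_{\mathbf j}.
$$
Indeed, the left side is $O(m^r)$. Where it is nonzero, some $\phi_{\mathbf j}$ with $|\mathbf j|>m$ is nonzero, and lowering the entries of $\mathbf j$ gives a term equal to one on the right. Apply Proposition \ref{fine} to all these $\phi_{\mathbf j}$ and $v_{\mathbf j}$. Since $\int v_{\mathbf j}D\ll2^{-m}V$, the error for the box is
$$
\ll m^{2r}\bigl(2^{-m}V+2^{nm}V^{1-1/p+\eps}\bigr).
$$
The choice $2^{(n+1)m}\asymp V^{1/p}$ is admissible in the proposition and finishes the proof of Theorem \ref{main}.
\qed

\begin{corollary}\label{all}
For every lattice $\Ga$ in $G$, irreducible or not, there is $c>0$ with
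$$
\Psi(T)=T_1\cdots T_r\,\bigl(1+O((\min\nolimits_kT_k)^{-c})\bigr).
$$
\end{corollary}

\prf
Write $G=\prod G_i$ such that the $\Ga_i=\Ga\cap G_i$ are irreducible lattices. Then $\Ga^0=\prod\Ga_i$ is normal in $\Ga$, of finite index $\iota$. Each coset of $\Ga^0$ in $\Ga$ is a product of cosets $\La_i$ of the $\Ga_i$ in their normalizers. Dividing by $\Ga^0$ instead of $\Ga$ in the definition of $\CP$ gives an $\iota$-sheeted covering
\begin{equation}\label{cover}
\coprod_{\Ga/\Ga^0}\ \prod_i\CP_{\La_i}\ \longrightarrow\ \CP_\Ga .
\end{equation}
Apply Theorem \ref{main} to each factor.
\qed

\section{The unweighted count}\label{unweighted}

In this section $\Ga$ is cocompact, $L=AM$, $V=T_1\cdots T_r$, and all limits are taken as $\min T_k\to\infty$. Let $\pi(T)$ be the number of $[\ga]\in\CE(\Ga)$ with $a_\ga^{\al_k}\le T_k$ for all $k$. Part (b) below decides the conjecture at the end of Section 3 of \cite{D1}. A bound of the same order as (a), for balls and with an unspecified constant, is in \cite{DL2}.

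\begin{theorem}\label{conj}
\begin{enumerate}
\item If $\Ga$ is irreducible, then
$$
\pi(T)\le\Bigl(\frac{2^rr!}{|W|}+o(1)\Bigr)\frac V{(\log V)^r}.
$$
\item If $\Ga$ is a direct product of lattices in groups of rank one, then $\pi(T)\sim\prod_kT_k/\log T_k$. For every other cocompact lattice,
$$
\limsup\ \pi(T)\prod_k\frac{\log T_k}{T_k}\ \le\ \frac34 .
$$
\end{enumerate}
\end{theorem}

We will show that most flats have no short periods, which forces their volume to be large. Let $\Ga$ be irreducible. The \emph{weight} of a set of classes is its contribution to $\Psi(T)$. If $y^{-1}\ga y\in A^+M$ and $\delta\in\Ga_\ga$, then $y^{-1}\delta y=e^Hm$ with $H\in\fa$ and $m\in M$. Put
$$
N(\delta)=\|e^H\|=\exp\sum_{\al>0}\dim(\fg_\al)\,|\al(H)| .
$$
Call $\ga$ \emph{generic} if $\fg_\delta\subset\Ad(y)\fl$ for each $\delta\in\Ga_\ga$ of infinite order.

\begin{lemma}\label{generic}
The classes which are not generic have weight $o(V)$.
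\end{lemma}

\prf
In rank one all classes are generic. For $r\ge2$ we use the method of \cite{PR,JKZ}. By \cite{Ma}, $\Ga$ is an arithmetic subgroup of $\mathbf G(k)$, where $\mathbf G$ is adjoint and absolutely simple over a number field $k$. Let $\mathbf W$ be the absolute Weyl group.

Suppose that $\ga$ is regular, with maximal torus $\mathbf T$, and that the image of the Galois group in the automorphisms of the character group of $\mathbf T$ contains $\mathbf W$. Let $\delta\in\Ga_\ga$ have infinite order, and let $\delta^j\in\mathbf T$ with $j\ge1$. The characters trivial on $\delta^j$ form a $\mathbf W$-stable subgroup of infinite index. It is zero, since $\mathbf W$ acts irreducibly. So $\delta$ is regular, and $\ga$ is generic.

Choose primes $\fp_1,\dots,\fp_m$ of large norm which split completely in a splitting field of $\mathbf G$. The maximal tori of $\mathbf G$ over $\mathbb F_{\fp_i}$ fall into types indexed by the conjugacy classes $\mathbf c$ of $\mathbf W$. If $\ga$ reduces to a regular element in a torus of type $\mathbf c$, then the Galois image meets $\mathbf c$, by \cite[Proposition 3.1]{JKZ}. If all types occur, then it contains $\mathbf W$, by Jordan's lemma.

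Let $\mathbf G(\mathbb F_{\fp})^+$ be the image of the simply connected group. It has bounded index in $\mathbf G(\mathbb F_\fp)$, and every maximal torus maps onto the quotient. Counting tori shows that in each of its cosets the regular elements of type $\mathbf c$ have proportion $|\mathbf c|/|\mathbf W|+o(1)$ as the norm of $\fp$ grows, compare \cite[Section 4]{JKZ}. By strong approximation the image of $\Ga$ in $\prod_i\mathbf G(\mathbb F_{\fp_i})$ contains $\prod_i\mathbf G(\mathbb F_{\fp_i})^+$. So the elements of this image which miss some type have proportion at most $|\mathbf W|(1-\frac1{2|\mathbf W|})^m$.

By Theorem \ref{main}, applied to the kernel of the reduction map, all cosets of this kernel carry asymptotically the same weight. As $m$ is arbitrary, the lemma follows.
\qed

\begin{lemma}\label{periods}
Let $\Psi^U(T)$ be the weight of the classes for which $\Ga_\ga$ contains some $\delta\ne1$ with $N(\delta)\le U$. There is $c>0$ with $\Psi^{V^c}(T)\ll V^{1-c}$. For each $\eps>0$ one has $\Psi^{V^{1-\eps}}(T)=o(V)$.
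\end{lemma}

\prf
Let $G=\Ga\CC$ with $\CC$ compact. Up to a constant, the weight of a set of classes is at most the number of their elements $\ga$ such that $y^{-1}\ga y\in E_T$ for some $y\in\CC$. For these we have $\|\ga\|\ll V$, and $\|\delta\|\ll U$ for the corresponding $\delta$. By (\ref{basic}) there are $O(U^{1+\eps/2})$ possible $\delta$.

Fix one of them, and fix $y\in\CC$ with $y^{-1}\delta y\in AM$. The centralizer $Z$ of $y^{-1}\delta y$ is $\theta$-stable and contains $A$. Up to $M$-conjugacy only finitely many groups $Z$ occur. The elements $y^{-1}\ga y$ with $\ga\in\Ga_\delta$ are uniformly separated in $Z$. By the polar integration formula for $Z$, the number of those with $\|\ga\|\ll V$ is
\begin{equation}\label{central}
\ll\int_{\|e^H\|\le CV}\exp\Bigl(\sum_{\al>0}\dim(\fz\cap\fg_\al)\,|\al(H)|\Bigr)\,dH .
\end{equation}

As $\Ga$ is irreducible, $\delta$ projects nontrivially to each simple factor. So $\fz$ contains no nonzero ideal of $\fg$, and the ideal $\fz^\perp+[\fz^\perp,\fz^\perp]$ is all of $\fg$. Hence no $H\ne0$ centralizes $\fz^\perp$, and the exponent in (\ref{central}) is strictly less than $\log\|e^H\|$. By homogeneity, (\ref{central}) is $O(V^{1-3c})$ for some $c>0$. This gives the first assertion.

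For the second, the non-generic $\ga$ are negligible by Lemma \ref{generic}. The $\delta$ of finite order have $N(\delta)=1$ and are negligible by the first assertion. In the remaining cases $\fz\subset\fl$, so (\ref{central}) is $O((\log V)^r)$. Their total contribution is $\ll U^{1+\eps/2}(\log V)^r=o(V)$.
\qed

We turn to the proof of Theorem \ref{conj}. Suppose that $\Ga_\ga$ contains no $\delta\ne1$ with $N(\delta)\le U$, where $U\ge1$. Then $\delta\mapsto H$ embeds $\Ga_\ga$ in $\fa$ as a lattice of covolume $\la_\ga$. This lattice meets the symmetric convex body $\{\|e^H\|\le U\}$ only in zero. The body has volume $|W|(\log U)^r/r!$, so Minkowski's theorem gives
$$
\la_\ga\ge\frac{|W|}{2^rr!}(\log U)^r .
$$
Moreover $\la_\ga\gg1$ for all $\ga$, because $X$ is compact. Now split the classes according to the thresholds $U=V^c$ and $U=V^{1-\eps}$, and use Lemma \ref{periods}. For any numbers $0\le t_\ga\ll\la_\ga$ with $\sum t_\ga\sim V$, summed over the classes counted by $\pi(T)$, we get
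\begin{equation}\label{inverse}
\sum\frac{t_\ga}{\la_\ga}\le O(V^{1-c})+\frac{o(V)}{(\log V)^r}+\frac{2^rr!}{|W|}\,\frac{(1+o(1))\,V}{((1-\eps)\log V)^r}.
\end{equation}
The choice $t_\ga=\la_\ga$ proves (a).

For (b) we use the notation of Corollary \ref{all}. Let $\Ga_i'$ be the projection of $\Ga$ to $G_i$ and $\Ga'=\prod\Ga_i'$. Let $r_i$, $W_i$, $V_i$ be the data of $G_i$. If $\la'$ denotes volumes with respect to $\Ga_i'$, then for $\ga=(\ga_i)$,
$$
\la_\ga=[\Ga'_\ga:\Ga_\ga]\prod_i\la'_{\ga_i}.
$$
If $\ga\notin\Ga^0$, then some $\ga_i$ lies in $\Ga'_\ga$ but not in $\Ga$, so the index is at least two.

The number $\pi(T)$ is the integral of $1/\la_\ga$ over the part of $\CP_\Ga$ above $E_T$. Lift this integral to the covering (\ref{cover}). Apply (\ref{inverse}) to $\Ga'_i$, taking for $t_{\ga_i}$ the volume of the part of $\CP_{\La_i}$ above the class of $\ga_i$. These volumes add up to $(1+o(1))V_i$ by Theorem \ref{main}. We obtain
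\begin{align*}
\pi(T)&\le(1+o(1))\,\frac{\iota+1}{2\iota}\prod_i\frac{2^{r_i}r_i!}{|W_i|}\,\frac{V_i}{(\log V_i)^{r_i}}\\
&\le(1+o(1))\,\frac{\iota+1}{2\iota}\prod_i\frac{r_i!}{r_i^{r_i}}\ \prod_k\frac{T_k}{\log T_k}.
\end{align*}
The last step uses $|W_i|\ge2^{r_i}$ and the inequality between the arithmetic and geometric means.

The constant is at most $3/4$ unless $\iota=1$ and all $r_i=1$. In that case $\Ga$ is a product of rank one lattices and the constant is one. Also $\la_\ga\le\prod_kl_k(a_\ga)\le\prod_k\log T_k$ in that case, so Corollary \ref{all} gives the matching lower bound.
\qed

\appendix
\section{Appendix: Class numbers in arbitrary degree}

Here we extend the class number asymptotics of \cite{D1,DH,DGS} to all degrees and signatures, with an error term and without conditions at finite primes.

Let $d=r_1+2r_2\ge2$. The monic real polynomials $P$ of degree $d$ whose roots $\rho_i$ have product one form an affine space. Let $dP$ be the Lebesgue measure in the $d-1$ free coefficients. For irreducible $P\in\Z[x]$ put
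$$
\mathcal H(P)=\sum_{\mathcal O}\frac{h(\mathcal O)R(\mathcal O)}{w(\mathcal O)},
$$
where $\mathcal O$ runs over the orders of $F=\Q[x]/(P)$ which contain $x$. Here $R$ is the regulator, $w$ is the number of roots of unity, and $h$ is the number of $F^\times$-classes of lattices in $F$ with multiplier ring $\mathcal O$.

If $P$ has signature $(r_1,r_2)$, list the numbers $\log|\rho_i|$ in decreasing order, first for the real and then for the complex places. Let $\mathcal R$ be the set of $P$ for which this vector lies in a given convex set. Let $V$ be a bound for $\prod_{i\ne j}\max(1,|\rho_i/\rho_j|)$ on $\mathcal R$.

\begin{theorem}
With $\kappa=1/(2(d-1)(d^2-1))$ one has
$$
\sum_{\substack{P\in\mathcal R\cap\Z[x]\\ P\ {\rm irreducible}}}\mathcal H(P)=\frac1{2^{r_1}(2\pi)^{r_2}}\int_{\mathcal R}|\disc P|^{1/2}\,dP+O(V^{1-\kappa+\eps}).
$$
Suppose that $r_2=0$, that $\mathcal R$ is given by $1<|\rho_k/\rho_{k+1}|^{k(d-k)}\le T_k$ for $1\le k<d$, and that $V=\prod T_k$. Then one can take $\kappa=1/(4(d-1)^2)$, provided all $T_k\ge V^\kappa$.
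\end{theorem}

\prf
Let $\mathbb K=\R^{r_1}\times\mathbb C^{r_2}\cong\R^d$. The elements of norm one form a Cartan subgroup $L$ of $\SL_d(\R)$. Give $\mathbb K^\times$ the product of the measures $dx/|x|$ and $|dz\wedge d\bar z|/|z|^2$, and give $L$ the quotient by $dt/|t|$ under the norm. We take $\Ga=\SL_d(\Z)$. For even $d$ the passage to $\PSL_d$ halves both $\mu(E)$ and $\int_ED$ when $E=-E$, so our theorems apply.

The space $\CP$ consists of the pairs of a unimodular lattice in $\mathbb K$ and a regular $l\in L$ which preserves it. The orbit is compact if and only if the characteristic polynomial $P$ of $l$ is irreducible. In that case the group of elements of norm $\pm1$ has $h(\mathcal O)$ orbits on the lattices with multiplier ring $\mathcal O$. Each has volume $2^{r_1}(2\pi)^{r_2}R(\mathcal O)/w(\mathcal O)$. Hence $\mu(\{l\})=2^{r_1}(2\pi)^{r_2}\mathcal H(P)$.

The map $l\mapsto P$ is a covering of constant degree on $L'$, with $dP=|\disc P|^{1/2}dl$ and $D(l)=|\disc P|$. The preimage of $\mathcal R$ is a disjoint union of a bounded number of sets as in Theorem \ref{general}. That theorem and Theorem \ref{main}, with $p=2(d-1)$ and $n=2d-3$, give the two assertions.
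\qed

For $d\ge3$ and general convex regions no $\kappa$ larger than $1/p=1/(2(d-1))$ is possible. To see this take $r_2=0$, $|\rho_1|\asymp t$, $|\rho_d|\asymp1/t$, the other roots of order one with separated absolute values, and $\bigl|\log|\rho_2|\bigr|\le c/t$. Then $|P(1)|<1$ or $|P(-1)|<1$, so the sum is empty. On the other hand $V\asymp t^{2(d-1)}$, and the integral is $\asymp V/t$.

\end{document}
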